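\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbf V}
\newcommand{\Per}{\mathbf P}
\newcommand{\KZ}{\mathbf{KZ}}
\newcommand{\Nash}{\mathcal N}
\newcommand{\Hol}{\mathcal A}
\newcommand{\Om}{\overline\Omega}
\newcommand{\Ralg}{\R_{\mathrm{alg}}}
\newcommand{\dR}{\mathrm{dR}}
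\newcommand{\ch}[1]{\llbracket #1\rrbracket}
\newcommand{\sy}[1]{\langle #1\rangle}
\newcommand{\mi}{\smallsetminus}
\newcommand{\fun}{\longrightarrow}
\DeclareMathOperator{\gsk}{\mathbf K_+}
\DeclareMathOperator{\ggk}{\mathbf K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\jcb}{Jcb}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\id}{id}

\title[Universal integration and periods]{Universal integration in real closed fields and the period conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the universal integral, in the sense of Hrushovski and Kazhdan, for semialgebraic sets with volume forms in an arbitrary real closed field $R$, archimedean or not. After $\sqrt{-1}$ is adjoined, the Grothendieck ring of bounded sets and volume-preserving maps is the ring of effective formal periods of Kontsevich and Nori. For $R\subseteq\R$ we deduce that two convergent integrals are related by the three rules of Kontsevich and Zagier exactly when their formal periods agree, that Ayoub's presentation of formal periods is valid without inverting $2\pi i$, and that the formal period is the only obstruction to a stable Moser theorem for Nash volume forms on cubes. The elementary, the cohomological and Ayoub's forms of the period conjecture are therefore equivalent to one another, and to the stable solvability of the Jacobian equation in algebraic functions.
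\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The approach to integration in \cite{HK} starts from an integral that is universal by construction, namely the class of a definable set in a Grothendieck ring, and then asks what that ring is. For $o$-minimal valued fields this question was taken up by Yin \cite{Yin1,Yin2}. He computed the ring without volume forms and set general volume forms aside, observing that the counting measure on the residue field is inadequate for them. Stout and Vermeulen \cite{SV} have since shown, in a much wider setting, how to transfer $\mathrm{RV}$-valued volume forms from the valued field to the $\mathrm{RV}$-sort. This leaves the basic question open: what is the universal integral in a real closed field? Over $\Q_p$ the answer is ordinary integration \cite{CH}. Over the reals, the underlying classification problem goes back to Blass and Schanuel, who considered it intractable (see \cite[Remark~2.3]{CV}). We solve its stable form here.

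Let $R$ be a real closed field, for instance the field $\Ralg$ of real algebraic numbers, $\R$, or $\R(\!(t^{\Q})\!)$. Set $C=R(i)$ and $I=[0,1]$. Two bounded semialgebraic subsets of $R^n$ are \emph{equidecomposable} if, outside sets of smaller dimension, there is a semialgebraic bijection between them with Jacobian $\pm1$. They are \emph{stably} equidecomposable if this holds after both are multiplied by a cube $I^k$. Let $\V$ be the Grothendieck ring of the stable classes. Every normalized integral that is additive and obeys the change of variables formula, such as the non-archimedean Lebesgue measure of \cite{Kai}, factors through $\V$. A proper convex valuation ring cannot be admitted as a definable set here, since translating its nonnegative part by $1$ would give $[I]=0$.

On the other side is the ring $\Per$ of \emph{effective formal periods} over $C$ \cite[\S4.1]{KZ}, \cite[Chapter~13]{HMS}. It is generated by symbols $(X,Y,\alpha,\gamma)$, where $Y\subseteq X$ are varieties, $\alpha$ is a relative de~Rham class, and $\gamma$ is a relative homology class. The only relations are bilinearity and compatibility with morphisms and boundary maps. Our main result, Theorem~\ref{main}, is a canonical isomorphism
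\[
\Phi:\V\otimes_RC\xrightarrow{\ \sim\ }\Per .
\]
It is obtained in three steps.
\begin{enumerate}[{Step} 1.]
\item We integrate differential forms over semialgebraic chains, with values in $\V\otimes_RC$, and show that Stokes' formula already holds there; see Proposition~\ref{stokes}.
\item Integration is thus a morphism of complexes of presheaves. By descent for the $h$-topology it induces a period pairing for all pairs of varieties, and hence a map $\Psi:\Per\fun\V\otimes_RC$; see Proposition~\ref{Psi}.
\item We attach a formal period to each bounded set, show that it is invariant under equidecomposition, and prove that these formal periods span $\Per$; see Lemmas~\ref{Phi} and~\ref{span}. This gives the inverse $\Phi$ of $\Psi$.
\end{enumerate}

Suppose now that $R\subseteq\R$. Then the formal period is a complete invariant in several elementary senses. Two sets of finite volume are stably equidecomposable if and only if their formal periods agree. Two absolutely convergent integrals are related by additivity, change of variables, and the Newton--Leibniz formula if and only if their formal periods agree (Corollary~\ref{complete}). For smooth integrands no cutting is needed. If $f$ and $g$ are positive Nash functions on a cube, then their integrals have the same formal period if and only if, after dummy variables are added,
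\[
f=(g\circ\varphi)\cdot\jcb\varphi
\]
for a single Nash diffeomorphism $\varphi$ of the cube (Theorem~\ref{moser}). This is an algebraic form of Moser's theorem \cite{Mos}. Moser's own construction takes primitives and so leaves the algebraic category, a difficulty pointed out in \cite[\S2.3]{CV}.

For $R=\Ralg$ it follows that the statements below are equivalent (Theorem~\ref{conj}).
\begin{enumerate}[(P1)]
\item The evaluation map $\Per\fun\CC$ is injective.
\item Two absolutely convergent semialgebraic integrals with the same value are related by the three rules just named.
\item Every algebraic function that is holomorphic near a closed unit polydisc and has integral $0$ over the unit cube is a sum of expressions $\partial_jg-g|_{z_j=1}+g|_{z_j=0}$, with $g$ algebraic and holomorphic near a closed unit polydisc, possibly in more variables.
\item Bounded semialgebraic subsets of $R^n$ with the same volume are stably equidecomposable.
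\item Every positive Nash function on $I^n$ with integral $1$ is the Jacobian of a Nash diffeomorphism of $I^m$, for some $m\geq n$.
\end{enumerate}
Similarly, Grothendieck's period conjecture in its strong form holds if and only if sets of equal volume become equidecomposable after multiplication by a polydisc (Corollary~\ref{groth}).

Statement (P2) is Conjecture~1 of Kontsevich and Zagier. They assert without proof in \cite[\S4.1]{KZ} that it is equivalent to its cohomological version, which in the formulation of Huber and M\"uller-Stach is (P1). We know of no proof in the literature; \cite[Chapter~12]{HMS} shows that the two definitions give the same numbers, but not that they give the same relations. Statement (P3) is Ayoub's \cite[Conjecture~1.1]{Ay3}. His ring was known to agree with $\Per$ after $2\pi i$ is inverted, through the comparison of motivic Galois groups \cite{Ay2,CG}; Corollary~\ref{ayoub} removes the localization. Statement (P4) is a variant of the geometric conjecture of Cresson and Viu-Sos \cite{CV}, whose maps are required to extend across the boundaries of the pieces. Using \cite{Viu}, they showed that their conjecture implies (P2). Statement (P5) appears to be new.

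Several of our tools are borrowed. Integrating $a_0\,da_1\wedge\dots\wedge da_p$ by pushing a chain forward along $(a_0,\dots,a_p)$ is an idea of Kontsevich and Soibelman, developed in \cite{HLTV}. The use of the $h$-topology follows \cite{HJ,HMS}. The treatment of convergent integrals by resolution is that of \cite{BB,Viu}, and computing homology with algebraic cubes is modeled on \cite{Ay1}. The diffeomorphisms in \S\ref{sec:cubes} come from the classical generating functions of symplectic geometry.

We do not prove any of (P1)--(P5), and our arguments give no bound on the number of variables that have to be added. For non-archimedean $R$ we determine the Grothendieck ring, but we do not know whether the corresponding semiring is cancellative.

\section{Preliminaries}

\begin{conv}
\emph{Definable} means semialgebraic with parameters in $R$, and \emph{compact} means definable, closed, and bounded. A property holds \emph{almost everywhere} on a definable set if it holds outside a definable subset of smaller dimension. We use $C^1$ cell decomposition and triangulation freely \cite{BCR}. A \emph{variety} is a reduced quasi-projective scheme over $C$, and a \emph{pair} $(X,Y)$ consists of a variety and a closed subvariety. The set $X(C)$ is regarded as a definable set.
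\end{conv}

Homology of definable sets is that of \cite{DK,Delfs}. If $R\subseteq\R$ then it agrees with the singular homology of the corresponding real sets.

\begin{defn}
The group of \emph{$p$-chains} in a definable set $A$ is
\[
S_p(A)=\varinjlim H_p(K,L;\Z),
\]
where $L\subseteq K\subseteq A$ are compact, $\dim K\leq p$, and $\dim L<p$. The boundary maps $H_p(K,L)\fun H_{p-1}(L)$ make $S_\bullet(A)$ a complex, functorial for continuous definable maps.
\end{defn}

\begin{rem}\label{chains}
The complex $S_\bullet(A)$ is the filtered union of the simplicial chain complexes of the triangulated compact subsets of $A$. We shall use the following standard consequences (see \cite{Delfs}, and \cite[\S3]{HLTV} for $R=\R$).

If $B\subseteq A$ is closed then $S_\bullet(A)/S_\bullet(B)$ computes $H_\bullet(A,B)$. The group $S_p(A)$ is generated by the chains $\ch M$, where $M$ is an oriented $p$-dimensional $C^1$ cell with compact closure in $A$. A chain is determined by its multiplicities almost everywhere, and the support of a nonzero $p$-chain has pure dimension $p$. We have $f_*\ch M=\ch{f(M)}$ if $f$ is a $C^1$ embedding on $M$, and $f_*\ch M=0$ if $\dim f(M)<p$. Up to a set of smaller dimension, every $M$ can be cut into cells of these two kinds.

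Write the coordinates of $R^{p+1}$ as $(y,x)$. Call a $p$-chain in $R^{p+1}$ \emph{vertical} if the projection of its support to the $x$-coordinates has dimension $<p$. Let $h$ be a bounded definable $C^1$ function of constant sign on a bounded open cell in $R^p$. Let $\Gamma(h)$ be the chain given by its graph, oriented by $x$. Let $E(h)$ be the chain given by the region between $\Gamma(0)$ and $\Gamma(h)$, multiplied by the sign of $h$. Then
\begin{equation}\label{prism}
\partial E(h)=\Gamma(h)-\Gamma(0)+\text{a vertical chain}.
\end{equation}
The chains $E(h)$ generate $S_{p+1}(R^{p+1})$. The chains $\Gamma(h)$ and the vertical chains generate $S_p(R^{p+1})$.
\end{rem}

For a pair $(X,Y)$, let $H_n(X,Y)$ be the homology of $(X(C),Y(C))$ with rational coefficients, and let $H^n_{\dR}(X,Y)$ be its algebraic de~Rham cohomology \cite[Chapter~3]{HMS}.

\begin{defn}\label{def:P}
The $C$-vector space $\Per$ is the quotient of
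\[
\bigoplus_{(X,Y),\,n}H^n_{\dR}(X,Y)\otimes_\Q H_n(X,Y),
\]
whose pure tensors are written $(X,Y,\alpha,\gamma)$, by the relations
\begin{align*}
(X,Y,f^*\alpha,\gamma)&=(X',Y',\alpha,f_*\gamma)&&\text{for }f:(X,Y)\fun(X',Y'),\\
(X,Y,\delta\alpha,\gamma)&=(Y,Z,\alpha,\partial\gamma)&&\text{for closed }Z\subseteq Y\subseteq X.
\end{align*}
For $R\subseteq\R$ this is the space of effective formal periods of \cite[\S13.1]{HMS}. It is then a ring under the K\"unneth product, and the period pairing defines a homomorphism $\ev:\Per\fun\CC$.
\end{defn}

\begin{lem}\label{affine}
The space $\Per$ does not change if only affine varieties are used in Definition~\ref{def:P}.
\end{lem}

\begin{proof}
By Jouanolou's lemma, each variety $X$ admits a torsor $p:\tilde X\fun X$ under a vector bundle with $\tilde X$ affine. The map $p$ induces isomorphisms in both theories. Send $(X,Y,\alpha,\gamma)$ to $(\tilde X,p^{-1}Y,p^*\alpha,p_*^{-1}\gamma)$. Given $f:X\fun X'$ and choices $\tilde X$, $\tilde X'$, the variety $\tilde X\times_{X'}\tilde X'$ is such a torsor over $\tilde X$, hence is affine, and it maps to both. So the assignment respects the first relation and, taking $f=\id$, does not depend on the choice of $\tilde X$. It respects the second relation because $p^{-1}Y$ is a possible choice of $\tilde Y$. It is inverse to the obvious map.
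\end{proof}

From now on all pairs are affine. The $h$-topology on quasi-projective $C$-schemes is generated by finite Zariski covers and projective surjections. The affine schemes, with the induced topology, have the same category of sheaves.

\begin{nota}\label{hyper}
Let $F$ be a complex, in nonnegative degrees, of presheaves of $C$-vector spaces on affine schemes of finite type. Assume that $F(X)\fun F(Y)$ is surjective for every pair $(X,Y)$, and write $F(X,Y)$ for the kernel. Let $J$ be an injective resolution of the $h$-sheafification of $F$; it has the same surjectivity property. Set $\HH^n(X,Y;F)=H^n(J(X,Y))$. There is a canonical map
\[
\kappa:H^n(F(X,Y))\fun\HH^n(X,Y;F),
\]
which is natural in $(X,Y)$ and in $F$ and commutes with the connecting maps of triples. By resolution of singularities, every scheme is $h$-covered by smooth affine varieties. So a morphism $F\fun F'$ that is a quasi-isomorphism on all smooth affine varieties induces isomorphisms on all the groups $\HH^n$.
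\end{nota}

Let $\Om^p(X)$ be the space of K\"ahler $p$-forms on $X$, modulo those whose pullback to every smooth variety is zero. It equals $\Omega^p(X)$ if $X$ is smooth. A morphism from a connected smooth variety to $X$ maps a dense open subset into a smooth locally closed subvariety of $X$. Hence $\Om^p(X)=0$ for $p>\dim X$. For the same reason, if $\dim X=p$ then a $p$-form that vanishes on a dense open subset of $X$ is zero in $\Om^p(X)$.

\begin{rem}\label{derham}
We need three facts on de~Rham cohomology.
\begin{enumerate}[(1)]
\item $\HH^n(X,Y;\Om)=H^n_{\dR}(X,Y)$. This is the description by $h$-differentials in \cite{HJ} and \cite[\S3.2]{HMS}, since $\Om$ and $\Omega$ have the same sheafification.
\item If $X$ is smooth and affine then $\kappa:H^n(\Omega^\bullet(X))\fun H^n_{\dR}(X)$ is bijective (\emph{loc.\ cit.}).
\item If $X$ is affine and $n>\dim X$ then $H^n_{\dR}(X,Y)=0$. Over $\CC$ this is Artin's vanishing theorem for constructible sheaves on affine varieties. The general case follows by base change.
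\end{enumerate}
\end{rem}

For a $C$-vector space $\Lambda$, let $S_\Lambda$ be the complex of presheaves $X\longmapsto\Hom(S_\bullet(X(C)),\Lambda)$.

\begin{lem}\label{descent}
For $F=S_\Lambda$ the map $\kappa$ is bijective. Thus
\[
\HH^n(X,Y;S_\Lambda)=\Hom_\Q(H_n(X,Y),\Lambda).
\]
\end{lem}

\begin{proof}
For $R=\R$ this is cohomological descent \cite[\S5.3]{Del}. In general, $S_\Lambda$ is defined on all quasi-projective schemes and is bounded below. By the same formalism it is enough to show that
\[
\Tot S_\bullet(X_\bullet(C))\fun S_\bullet(X(C))
\]
is a quasi-isomorphism whenever $X_\bullet$ is the \v Cech nerve of a finite Zariski cover or of a projective surjection. The first case is the Mayer--Vietoris theorem.

In the second case, let $K\subseteq X(C)$ be compact and let $K_m\subseteq X_m(C)$ be its preimage, which is also compact. Choose a compact $L\subseteq K$ of smaller dimension such that $K_0\fun K$ has a continuous definable section over $K\mi L$. The group $H_q(K_m,L_m)$ is the Borel--Moore homology of $K_m\mi L_m$ and is functorial for proper maps. So the section contracts the augmented complex
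\[
\cdots\fun H_q(K_1,L_1)\fun H_q(K_0,L_0)\fun H_q(K,L)\fun0 .
\]
Hence the assertion holds for $(K,L)$ and, by induction on $\dim K$, for $K$. Now take the union over all $K$.
\end{proof}

\section{Grothendieck semirings with volume forms}

\subsection{The universal integral}

\begin{defn}
Let $X,Y\subseteq R^n$ be definable, $n\geq1$. We write $X\sim Y$ if there is a definable $C^1$ diffeomorphism with Jacobian $\pm1$ between open sets that differ from $X$ and $Y$ by sets of dimension $<n$. We say that $X$ has \emph{finite size} if $X\sim Y$ for some bounded $Y$. The classes of the sets of finite size form a monoid $\gsk\vol[n]$ under disjoint union, with groupification $\ggk\vol[n]$. Set
\[
\V=\varinjlim\ggk\vol[n],\qquad \V_C=\V\otimes_RC,
\]
where the transition maps are given by $X\longmapsto I\times X$.
\end{defn}

Here the cartesian product makes $\V$ a commutative ring with unit $[I]$, and $a\longmapsto[(0,a)]$, for $a\geq0$, makes it an $R$-algebra. Definable subsets and finite unions of sets of finite size have finite size.

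For a definable function $f\geq0$ on $R^n$, let $U(f)=\{(y,x):0<y<f(x)\}$. A definable function $f$ is \emph{summable} if $U(|f|)$ has finite size. In that case we set
\[
\int f=[U(f^+)]-[U(f^-)]\in\V .
\]
Partial functions are extended by zero. Throughout the paper the sign $\int$ refers to this $\V$-valued integral. If $X$ has finite size then $\int1_X=[X]$.

\begin{lem}\label{summable}
\leavevmode
\begin{enumerate}[(1)]
\item The summable functions on $R^n$ form an $R$-vector space that is stable under multiplication by bounded definable functions, and $\int$ is $R$-linear.
\item Let $\varphi:A\fun B$ be a definable $C^1$ diffeomorphism of open sets. Then $f$ is summable on $B$ if and only if $(f\circ\varphi)|\jcb\varphi|$ is summable on $A$, and the two integrals are equal.
\item If $a_0,\dots,a_n$ are bounded definable functions on an open set $A\subseteq R^n$, then $a_0\jcb(a_1,\dots,a_n)$ is summable on $A$.
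\end{enumerate}
\end{lem}

\begin{proof}
For $f,g\geq0$, the shear $(y,x)\longmapsto(y+f(x),x)$ shows that $U(f+g)$ is equidecomposable with the disjoint union of $U(f)$ and $U(g)$. Scaling one coordinate by $a>0$ preserves the relation $\sim$ and boundedness, and $I\times U(af)\sim(0,a)\times U(f)$. Also $U(|g|)\subseteq U(|f|)$ if $|g|\leq|f|$. This gives (1). For (2), use the map $(y,x)\longmapsto(y/|\jcb\varphi(x)|,\varphi(x))$. For (3), cut $A$ into open pieces on which the Jacobian vanishes or $(a_1,\dots,a_n)$ is a diffeomorphism onto a bounded set, and apply (1) and (2).
\end{proof}

By a \emph{$p$-form} on a definable set $A$ we mean a $C$-linear combination $\omega$ of expressions $a_0\,da_1\wedge\dots\wedge da_p$, where the $a_j:A\fun R$ are continuous and definable. Let $\ch M$ be a generator of $S_p(A)$, and parametrize $M$ by an open subset of $R^p$, preserving orientation. The pullback of $\omega$ is defined almost everywhere and has the form $(f+ig)\,dx$, where $dx=dx_1\wedge\dots\wedge dx_p$. By Lemma~\ref{summable}, $f$ and $g$ are summable, and
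\[
\int_M\omega=\int f+i\int g\in\V_C
\]
is independent of the parametrization and additive under subdivision of $M$. By Remark~\ref{chains}, this defines $\int_c\omega$ for all $c\in S_p(A)$. For a continuous definable map $\varphi$ we have
\begin{equation}\label{push}
\int_{\varphi_*c}\omega=\int_c\varphi^*\omega .
\end{equation}
Indeed, this is tautological on a cell that $\varphi$ embeds, and both sides vanish on a cell whose image has dimension $<p$.

\begin{prop}\label{stokes}
For every $c\in S_{p+1}(A)$ and every $p$-form $\eta$ on $A$,
\[
\int_cd\eta=\int_{\partial c}\eta\quad\text{in }\V_C .
\]
\end{prop}

\begin{proof}
We may assume $\eta=a_0\,da_1\wedge\dots\wedge da_p$. Applying \eqref{push} to the map $(a_0,\dots,a_p)$, we may further assume $A=R^{p+1}$ and $\eta=y\,dx$, and then $c=E(h)$. The left side is $\int h$. The form $y\,dx$ vanishes on $\Gamma(0)$ and on vertical chains, so by \eqref{prism} the right side is $\int h$ too.
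\end{proof}

\subsection{The archimedean case}

In this subsection $R\subseteq\R$. Lebesgue measure, applied to the real sets defined by the same formulas, gives a homomorphism $\vol:\V\fun\R$.

\begin{lem}\label{cancel}
The monoid $\gsk\vol[n]$ is cancellative.
\end{lem}

\begin{proof}
Nonnegative rationals act on the monoid by scaling the first coordinate. Shearing cells shows that every bounded set is equidecomposable with some $U(f)$, so $(a+b)x=ax+bx$. Write $x\leq y$ if $x+w=y$ for some $w$.

Suppose that $x+z=y+z$. Then $x$ and $y$ have the same volume, and if it is zero then $x=y=0$. Otherwise there is a small cube, with class $q$, such that $q\leq x$ and $q\leq y$. Since $R$ is archimedean, $z\leq Mq$ for some integer $M\geq1$. Let $N=3M$ and, for $0\leq j<N$,
\[
u_j=\tfrac{N-1-j}{N}\,x+\tfrac jN\,y .
\]
One of the two coefficients is at least $1/3$, so $z/N\leq q/3\leq u_j$. Since $x/N+z/N=y/N+z/N$, we obtain $u_j+x/N=u_j+y/N$. These $N$ equalities form a chain from $x$ to $y$.
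\end{proof}

\begin{lem}\label{convergent}
Every absolutely integrable definable function is summable. Every definable set of finite volume has finite size.
\end{lem}

\begin{proof}
We may assume that the function $f$ is Nash and nowhere zero on an open cell in $R^n$. Let $W$ be the projective closure of its graph and $\omega$ the rational form $y\,dx$ on $W$. Choose, over $R$, a projective resolution $\tilde W\fun W$ and a strict normal crossing divisor $D\subseteq\tilde W$ that contains the exceptional locus, the zeros and poles of $\omega$, and the preimages of the points at infinity and of the frontier of the graph. The part $M$ of the graph that lies off $D$ is a union of definably connected components of $(\tilde W\mi D)(R)$.

At a point of the closure of $M$, take local coordinates $z$ in which $D$ is contained in $z_1\cdots z_n=0$. Then $M$ contains the germ of an open orthant, and $\omega$ is a unit times $z^\nu dz$ with $\nu\in\Z^n$. Absolute convergence forces all $\nu_j\geq0$. So the closure of $M$ misses the polar divisor of $\omega$. Remove from $\tilde W$ this divisor and the quadric on which the sum of the squares of the homogeneous coordinates vanishes. What remains is an affine variety on which $\omega$ is regular and in which $M$ has compact closure. Thus $f\,dx$ is almost everywhere a sum of terms $a_0\,da_1\wedge\dots\wedge da_n$ with bounded $a_j$, and Lemma~\ref{summable}(3) applies.

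A set of finite volume is equidecomposable with $U(f)$, where $f$ is the length of its fibers in the first coordinate. This gives the second assertion.
\end{proof}

\begin{defn}\label{def:KZ}
Let $\KZ$ be the abelian group generated by the pairs $(A,f)$, where $A\subseteq R^n$ is definable, $n\geq0$, and $f$ is definable and absolutely integrable on $A$, subject to the following rules.
\begin{enumerate}[({Rule} 1)]
\item $(A,f)$ is additive in $A$ and in $f$, and is zero if $\dim A<n$.
\item $(B,f)=(A,(f\circ\varphi)|\jcb\varphi|)$ for every definable $C^1$ diffeomorphism $\varphi:A\fun B$ of open sets.
\item Let $A=\{(y,x):x\in B,\ g(x)<y<h(x)\}$ with $g\leq h$ definable. Let $F$ be definable, continuous in $y$ on $[g(x),h(x)]$, and differentiable in $y$ on $A$, with $\partial_yF$ absolutely integrable. Then
\[
(A,\partial_yF)=\bigl(B,\,F(h(x),x)-F(g(x),x)\bigr).
\]
\end{enumerate}
Two integrals are \emph{related by the three rules} if they are equal in $\KZ$. Complex integrands are split into real and imaginary parts.
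\end{defn}

\begin{prop}\label{KZ}
The assignment $(A,f)\longmapsto\int f$ is an isomorphism $\KZ\fun\V$.
\end{prop}

\begin{proof}
By Lemmas~\ref{convergent} and~\ref{summable}, it is defined and respects the first two rules. For the third, cut $A$ into bands on which $F$ is $C^1$ and $\partial_yF$ has constant sign. The right sides telescope, so we may assume that there is one band and $\partial_yF>0$. Let $H=F(h,x)-F(g,x)$, which is absolutely integrable and hence summable. The map
\[
(y,x)\longmapsto(F(y,x)-F(g(x),x),\,x)
\]
carries $A$ onto $U(H)$ and has Jacobian $\partial_yF$ almost everywhere. So $\int\partial_yF=[U(H)]=\int H$.

In the other direction, $[X]\longmapsto(X,1)$ is well-defined on each $\ggk\vol[n]$ by the first two rules. The third rule with $F=y$ gives $(U(f),1)=(A,f)$ for $f\geq0$. Hence this map is compatible with the transition maps and is the required inverse.
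\end{proof}

\begin{rem}
The third rule is often stated as Stokes' formula. By Proposition~\ref{stokes}, the group $\KZ$ does not change if one adds Stokes' formula for all compact chains and all forms with continuous definable coefficients.
\end{rem}

\section{Grothendieck homomorphisms}

In this section $R$ is again an arbitrary real closed field.

\subsection{From formal periods to volumes}

A K\"ahler form on an affine variety $X$ gives a form on the definable set $X(C)$. Its integrals depend only on its image in $\Om(X)$, because every cell can be cut into pieces that lie in smooth locally closed subvarieties. By \eqref{push} and Proposition~\ref{stokes}, integration is a morphism of complexes of presheaves
\[
\mathcal I:\Om\fun S_{\V_C}.
\]

\begin{prop}\label{Psi}
There is a $C$-linear map $\Psi:\Per\fun\V_C$ such that
\[
\Psi(X,Y,\kappa\omega,[c])=\int_c\omega
\]
for every closed form $\omega\in\Om^n(X,Y)$ and every relative $n$-cycle $c$.
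\end{prop}

\begin{proof}
Apply $\HH^n(X,Y;-)$ to $\mathcal I$. By Remark~\ref{derham}(1) and Lemma~\ref{descent}, the result is a map
\[
H^n_{\dR}(X,Y)\fun\Hom_\Q(H_n(X,Y),\V_C).
\]
It is natural in $(X,Y)$ and commutes with the connecting maps. So it respects the relations of Definition~\ref{def:P} and, by Lemma~\ref{affine}, defines $\Psi$. The formula expresses the naturality of $\kappa$ in the complex.
\end{proof}

If $R\subseteq\R$ then $\vol\circ\,\mathcal I$ is ordinary integration, and the same construction yields the usual period pairing. Thus $\vol\circ\,\Psi=\ev$.

\subsection{From volumes to formal periods}

Let $X$ be an affine variety defined over $R$. Let $c\in S_p(X(R))$ be a chain of \emph{real} points and $\omega\in\Om^p(X)$. The Zariski closure of a definable subset of $X(R)$ has the same dimension as the subset. So there are closed subvarieties $Z\subseteq W\subseteq X$ with $\dim W\leq p$ and $\dim Z<p$ such that $W$ supports $c$ and $Z$ supports $\partial c$. For reasons of dimension, $\omega|_W$ is closed and belongs to $\Om^p(W,Z)$. We set
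\[
\sy{c,\omega}=(W,Z,\kappa(\omega|_W),[c])\in\Per .
\]
Any two choices of $(W,Z)$ are contained in a third, so this is independent of the choice. It is additive in $c$ and $C$-linear in $\omega$. By Proposition~\ref{Psi},
\begin{equation}\label{Psisym}
\Psi\sy{c,\omega}=\int_c\omega .
\end{equation}

\begin{lem}\label{symbols}
\leavevmode
\begin{enumerate}[(1)]
\item $\sy{f_*c,\omega}=\sy{c,f^*\omega}$ for every morphism $f$ defined over $R$.
\item $\sy{c,d\eta}=\sy{\partial c,\eta}$.
\item If $\omega$ restricts to zero on the cells that make up $c$, then $\sy{c,\omega}=0$.
\item If $\omega\in\Om^p(X,Y)$ is closed and $Y$ supports $\partial c$, then $(X,Y,\kappa\omega,[c])=\sy{c,\omega}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ and $Z$ be the Zariski closures of the supports of $c$ and $\partial c$. For (1), map $(W,Z)$ to the pair of the closures of $f(W)$ and $f(Z)$. For (4), map it to $(X,Y)$. In both cases apply the first relation of Definition~\ref{def:P}. In (2), the form $\eta|_Z$ is closed and $\delta\kappa(\eta|_Z)=\kappa(d\eta|_W)$, so the second relation for the triple $(W,Z,\emptyset)$ applies.

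For (3), each irreducible component of $W$ contains a $p$-dimensional cell of the support of $c$ that consists of smooth points of $W$. This cell is Zariski dense in the component, and its tangent spaces span those of $W$ over $C$. Hence $\omega$ vanishes on a dense open subset of $W$ and is zero in $\Om^p(W)$.
\end{proof}

\begin{lem}\label{Phi}
There is a $C$-linear map $\Phi:\V_C\fun\Per$ with $\Phi[X]=\sy{\ch X,dx}$ for every bounded definable $X\subseteq R^n$. It satisfies
\begin{equation}\label{Phisym}
\Phi\Bigl(\int_c\omega\Bigr)=\sy{c,\omega}
\end{equation}
for all $c$ and $\omega$ as above.
\end{lem}

\begin{proof}
Put $\Phi_n(X)=\sy{\ch X,dx}$, where $X$ has the standard orientation. This is additive and ignores sets of dimension $<n$. Let $\varphi:X\fun X'$ be a definable diffeomorphism of bounded open sets with constant Jacobian $\epsilon=\pm1$. Let $c$ be its graph, oriented by $X$, in the space $R^{2n}$ with coordinates $(x,x')$. The two projections send $c$ to $\ch X$ and $\epsilon\ch{X'}$, and $dx-\epsilon\,dx'$ restricts to zero on $c$. By Lemma~\ref{symbols},
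\[
\Phi_n(X)=\sy{c,dx}=\epsilon\sy{c,dx'}=\Phi_n(X').
\]
So $\Phi_n$ is defined on $\ggk\vol[n]$.

For $h$ as in Remark~\ref{chains}, with domain $A\subseteq R^p$, Lemma~\ref{symbols} and \eqref{prism} give
\begin{equation}\label{graph}
\sy{E(h),dy\wedge dx}=\sy{\Gamma(h),y\,dx}.
\end{equation}
If $h$ is a constant $a>0$, this reads $\Phi_{p+1}((0,a)\times A)=a\,\Phi_p(A)$. Hence the maps $\Phi_n$ are compatible with the transition maps and define an $R$-linear map on $\V$, which we extend to $\V_C$.

It is enough to prove \eqref{Phisym} for $\omega=a_0\,da_1\wedge\dots\wedge da_p$, with regular functions $a_j$ defined over $R$. By \eqref{push} and Lemma~\ref{symbols}(1), we may assume $c\in S_p(R^{p+1})$ and $\omega=y\,dx$. If $c$ is vertical then both sides vanish. If $c=\Gamma(h)$ then the assertion is \eqref{graph}.
\end{proof}

\begin{lem}\label{span}
The elements $\sy{c,\omega}$ span $\Per$.
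\end{lem}

\begin{proof}
Let $s=(X,Y,\alpha,\gamma)$ be a symbol of degree $n$, with $X$ closed in $\A^N$. We argue by induction on $n$. We may assume that $\gamma$ is the class of a nonzero chain. Regard it as a chain $c$ in $R^{2N}=C^N$, and let $W$ and $Z_0$ be the Zariski closures in $\A^{2N}$ of the supports of $c$ and $\partial c$. They are defined over $R$, $W$ has pure dimension $n$, and $\dim Z_0<n$. The morphism
\[
\lambda:\A^{2N}\fun\A^N,\qquad(u,v)\longmapsto u+iv,
\]
maps $(W,Z_0)$ to $(X,Y)$ and $[c]$ to $\gamma$. So $s=(W,Z_0,\lambda^*\alpha,[c])$.

Let $Z$ be the union of $Z_0$ and the singular locus of $W$. By Remark~\ref{derham}(3), $H^n_{\dR}(Z,Z_0)=0$. Hence $\lambda^*\alpha$ comes from a class $\alpha_1\in H^n_{\dR}(W,Z)$, and $s=(W,Z,\alpha_1,[c])$.

Choose a resolution $\tilde W\subseteq W\times\mathbb P^M$ of $W$, defined over $R$, that is an isomorphism over $W\mi Z$. Let $W'\subseteq\tilde W$ be the complement of the quadric $t_0^2+\dots+t_M^2=0$, and let $D\subseteq W'$ be the preimage of $Z$. Then $W'$ is smooth and affine of dimension $n$, and $\dim D<n$. Since $W'(R)=\tilde W(R)$, the map $W'(R)\fun W(R)$ is proper. So, after its cells are cut along $Z$, the chain $c$ lifts to a chain $c'\in S_n(W'(R))$. The boundary of $c'$ is supported in $D$, because the map is a homeomorphism off $D$. Thus $s=(W',D,\alpha_2,[c'])$, where $\alpha_2$ is the pullback of $\alpha_1$.

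By Remark~\ref{derham}(2), the image of $\alpha_2$ in $H^n_{\dR}(W')$ is the class of some $\omega\in\Omega^n(W')=\Om^n(W',D)$. Therefore $\alpha_2=\kappa\omega+\delta\beta$ with $\beta\in H^{n-1}_{\dR}(D)$. By Lemma~\ref{symbols}(4),
\[
s=\sy{c',\omega}+(D,\emptyset,\beta,[\partial c']).
\]
The last term has degree $n-1$, and it is absent if $n=0$.
\end{proof}

\begin{thm}\label{main}
For every real closed field $R$, the maps
\[
\Phi:\V\otimes_RC\fun\Per\qquad\text{and}\qquad\Psi:\Per\fun\V\otimes_RC
\]
are mutually inverse isomorphisms, under which the cartesian product of sets corresponds to the K\"unneth product of symbols.
\end{thm}

\begin{proof}
By \eqref{Psisym} and \eqref{Phisym}, the two maps interchange $\int_c\omega$ and $\sy{c,\omega}$. The former elements span $\V_C$, since $[X]=\int_{\ch X}dx$. The latter span $\Per$ by Lemma~\ref{span}. Finally, $\sy{\ch{X\times X'},dx\wedge dx'}$ is the K\"unneth product of $\sy{\ch X,dx}$ and $\sy{\ch{X'},dx'}$.
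\end{proof}

We call $\Phi[X]$ and $\Phi(\int f)$ the \emph{formal periods} of $X$ and of $f$.

\begin{cor}\label{complete}
Let $R\subseteq\R$.
\begin{enumerate}[(1)]
\item Two definable subsets of $R^n$ of finite volume are stably equidecomposable if and only if they have the same formal period.
\item Two absolutely convergent definable integrals are related by the three rules if and only if they have the same formal period.
\end{enumerate}
\end{cor}

\begin{proof}
Combine Theorem~\ref{main} with Lemmas~\ref{cancel} and~\ref{convergent} for (1), and with Proposition~\ref{KZ} for (2).
\end{proof}

\section{Concerning Nash functions on cubes}\label{sec:cubes}

In this section $R\subseteq\R$. We show that, for Nash integrands on cubes, either the third rule or the second rule alone accounts for all equalities of formal periods.

\subsection{The Newton--Leibniz formula alone}

\begin{nota}
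Let $\Nash_n$ be the ring of functions on $I^n$ that extend to Nash functions, over $R$, on a neighborhood of $I^n$. Adding dummy variables gives inclusions $\Nash_n\subseteq\Nash_{n+1}$; set $\Nash=\bigcup_n\Nash_n$. Let $\St\subseteq\Nash$ be the subspace spanned by the elements
\begin{equation}\label{St}
\partial_jg-g|_{x_j=1}+g|_{x_j=0},\qquad g\in\Nash,\ j\geq1,
\end{equation}
and write $\equiv$ for congruence modulo $\St$. By Proposition~\ref{KZ}, integration over the cube induces a map $e:\Nash/\St\fun\V$.
\end{nota}

\begin{lem}\label{rename}
The class of a function in $\Nash/\St$ does not change if its variables are renamed injectively.
\end{lem}

\begin{proof}
It is enough to replace one variable $x$ by a variable $y$ that does not occur. Suppressing the other variables, we have
\[
f(x)\equiv\partial_y\bigl(yf(xy)\bigr)=\partial_x\bigl(xf(xy)\bigr)\equiv f(y).\qedhere
\]
\end{proof}

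A \emph{Nash $p$-cube} in an affine variety $X\subseteq\A^N$ is a map $\sigma:I^p\fun X(C)$ whose coordinates lie in $\Nash_p\otimes_RC$. It is \emph{degenerate} if it is independent of one of the variables. Let $Q_\bullet(X)$ be the complex of Nash cubes modulo the degenerate ones. The assignment $\sigma\longmapsto\sigma_*\ch{I^p}$ is a natural chain map $Q_\bullet(X)\fun S_\bullet(X(C))$.

\begin{lem}\label{cubes}
This chain map is a quasi-isomorphism if $X$ is smooth or, more generally, a union of finitely many smooth closed subvarieties all of whose intersections are smooth.
\end{lem}

\begin{proof}
Let $X$ be smooth. Since $R$ is archimedean, the usual subdivision argument shows that the normalized complex $Q'_\bullet$ of continuous definable cubes computes the homology of $X(C)$. So it is enough to compare $Q_\bullet(X)$ with $Q'_\bullet$. By \cite[\S8.9]{BCR}, there is a Nash retraction $r$ of an open neighborhood of $X(C)$ in $R^{2N}$ onto $X(C)$. For a continuous definable cube $\sigma$, consider the Bernstein polynomial
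\[
B_m\sigma(x)=\sum_{k\in\{0,\dots,m\}^p}\sigma(k/m)\prod_{j=1}^p\binom m{k_j}x_j^{k_j}(1-x_j)^{m-k_j}.
\]
The operator $B_m$ commutes with restriction to faces and preserves degeneracy, and $B_m\sigma$ converges uniformly to $\sigma$. Given a finite set of cubes that is closed under taking faces, we may therefore choose $m$ such that
\[
H\sigma(s,x)=r\bigl((1-s)\sigma(x)+sB_m\sigma(x)\bigr)
\]
is defined on $I^{p+1}$ for all of them. On the subcomplex that they generate, $H$ is a chain homotopy between the inclusion and the chain map $b:\sigma\longmapsto r\circ B_m\sigma$. The map $b$ takes values in $Q_\bullet(X)$, and $H\sigma$ is Nash if $\sigma$ is. Hence every cycle $z$ of $Q'_\bullet$ is homologous to a Nash cycle $bz$. If $z$ is Nash and $z=\partial w$ in $Q'_\bullet$, then $z$ is homologous in $Q_\bullet(X)$ to $bz=\partial(bw)$. This settles the smooth case.

Now let $X=X_1\cup\dots\cup X_k$. By analytic continuation, each Nash cube in $X$ lies in some $X_j$. So $Q_\bullet(X)$ is the sum of the $Q_\bullet(X_j)$, and the same holds for $S_\bullet$ by triangulation. Both complexes thus have a Mayer--Vietoris sequence for $X_1\cup\dots\cup X_{k-1}$ and $X_k$, and the assertion follows by induction on $k$.
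\end{proof}

\begin{thm}\label{nash}
The map $e:\Nash/\St\fun\V$ is an isomorphism.
\end{thm}

\begin{proof}
Let $\Lambda=(\Nash/\St)\otimes_RC$; it is enough to show that $e:\Lambda\fun\V_C$ is bijective. Let $Q_\Lambda$ be the complex of presheaves $X\longmapsto\Hom(Q_\bullet(X),\Lambda)$. For $\omega\in\Om^p(X)$ and a Nash $p$-cube $\sigma$, write $\sigma^*\omega=f\,dx$ and let $\mathcal J(\omega)(\sigma)$ be the class of $f$ in $\Lambda$. The function $f$ is well-defined because it is analytic and $\sigma$ maps some open subset of the cube into a smooth locally closed subvariety. It is zero if $\sigma$ is degenerate. The definition of $\St$ and Lemma~\ref{rename} give $\mathcal J(d\eta)(\sigma)=\mathcal J(\eta)(\partial\sigma)$. So we have morphisms of complexes of presheaves
\[
\Om\xrightarrow{\ \mathcal J\ }Q_\Lambda\longleftarrow S_\Lambda .
\]
By Lemma~\ref{cubes} and Notation~\ref{hyper}, the second one induces isomorphisms on $\HH^n$. As in Proposition~\ref{Psi}, we obtain a map $\Theta:\Per\fun\Lambda$. Applying $e$ to the coefficients turns $\mathcal J$ into the restriction of $\mathcal I$ to Nash cubes. Hence $e\circ\Theta=\Psi$, and $e$ is surjective by Theorem~\ref{main}.

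Let $f\in\Nash_n$. By the Artin--Mazur theorem \cite[Theorem~8.4.4]{BCR}, there are an affine variety $X$, a morphism $X\fun\A^n$, and a regular function $g$ on $X$, all defined over $R$, together with a Nash section $\sigma:I^n\fun X(R)$ along which the morphism is \'etale, such that $f=g\circ\sigma$. After inverting the sum of the squares of real equations for the non-\'etale locus, we may assume that $X$ is \'etale over $\A^n$. Let $Y\subseteq X$ be the preimage of the union of the hyperplanes $x_j=0$ and $x_j=1$, and let $\omega=g\,dx\in\Om^n(X,Y)$. By Lemma~\ref{symbols}(4) and \eqref{Phisym},
\[
\Phi(e(f))=(X,Y,\kappa\omega,[\sigma]).
\]
Lemma~\ref{cubes} applies to both $X$ and $Y$. So $S_\Lambda(X,Y)\fun Q_\Lambda(X,Y)$ is a quasi-isomorphism, and $\mathcal J(\omega)$ is cohomologous to the restriction of a cocycle $\xi\in S^n_\Lambda(X,Y)$. By the construction of $\Theta$, its value on the symbol above is $\xi(\sigma_*\ch{I^n})$. Since $\sigma$ is a relative cycle, this equals $\mathcal J(\omega)(\sigma)$, which is the class of $f$. Thus $\Theta\circ\Phi\circ e=\id$, and $e$ is injective.
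\end{proof}

Let $\Hol$ be the ring of functions in finitely many of the variables $z_1,z_2,\dots$ that are holomorphic near the closed unit polydisc and algebraic over $C(z)$. Let $\St_\Hol$ be the span of the elements \eqref{St} with $g\in\Hol$. The quotient $\Hol/\St_\Hol$ is Ayoub's space of effective periods \cite{Ay2}.

\begin{cor}\label{ayoub}
Taking formal periods induces an isomorphism $\Hol/\St_\Hol\fun\Per$.
\end{cor}

\begin{proof}
Restriction to the cube embeds $\Hol$ in $\Nash\otimes_RC$. By Theorems~\ref{main} and~\ref{nash}, it is enough to show that this induces an isomorphism of the quotients. In one variable put
\[
Tf(z)=\tfrac12f\bigl(\tfrac z2\bigr)+\tfrac12f\bigl(\tfrac{1+z}2\bigr),
\]
and in general let $T$ act in this way on every variable. With a new variable $w$ and $u=z(1+w)/2$, we have
\[
f(z)-\tfrac12f\bigl(\tfrac z2\bigr)\equiv\partial_w\bigl(\tfrac{1+w}2f(u)\bigr)=\partial_z\bigl(\tfrac z2f(u)\bigr)\equiv\tfrac12f\bigl(\tfrac{1+w}2\bigr).
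\]
With Lemma~\ref{rename}, this gives $f\equiv Tf$. The substitutions used here and in that lemma map the closed bidisc into the closed disc, so $f-Tf\in\St_\Hol$ if $f\in\Hol$.

Every $f\in\Nash\otimes_RC$ is holomorphic on a complex neighborhood of its cube, and hence $T^kf\in\Hol$ for large $k$. This proves surjectivity. The operator $T$ sends the element \eqref{St} formed with $g$ to the one formed with $2Tg$. So every $f\in\St\otimes_RC$ satisfies $T^kf\in\St_\Hol$ for large $k$. This proves injectivity.
\end{proof}

\subsection{Change of variables alone}

A \emph{Nash diffeomorphism of $I^m$} is a Nash diffeomorphism between neighborhoods of $I^m$ that maps $I^m$ onto itself. For positive $f,g\in\Nash_n$, write $f\approx g$ if $f=(g\circ\varphi)\jcb\varphi$ for some Nash diffeomorphism $\varphi$ of $I^{n+1}$. This is an equivalence relation.

\begin{lem}\label{step}
Let $\mathcal F$ be a bounded subset of a finite-dimensional subspace of $\Nash_n$ whose members have a common positive lower bound. Let $u\in\Nash_n$ vanish on the faces $x_j=0$ and $x_j=1$. Then there is an $\epsilon_0>0$ such that $f\approx f+\epsilon\,\partial_ju$ for all $f\in\mathcal F$ and all $\epsilon\in R$ with $0<\epsilon<\epsilon_0$.
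\end{lem}

\begin{proof}
All the smallness conditions on $\epsilon$ below are uniform in $f\in\mathcal F$. Set $g=f+\epsilon\,\partial_ju$, which we may assume to be positive, and
\[
D=\{(x,y):x\in I^n,\ -f(x)\leq y\leq0\},\quad
D'=\{(x,y):x\in I^n,\ -f(x)\leq y\leq\epsilon\,\partial_ju(x)\}.
\]
The maps $\ell(x,s)=(x,-f+sf)$ and $\ell'(x,s)=(x,-f+sg)$ carry $I^{n+1}$ onto $D$ and $D'$, with Jacobians $f$ and $g$. So it is enough to find a Nash diffeomorphism $D\fun D'$ with Jacobian $1$.

Consider the generating function $G(x,y)=\epsilon\,u(x)\,(1+y/f(x))^2$ and the maps
\[
\alpha(x,y)=(x,\ y+\partial_jG),\qquad\beta(x,y)=(x+(\partial_yG)\,\mathbf e_j,\ y),
\]
where $\mathbf e_j$ is the $j$th unit vector. Both have Jacobian $1+\partial_j\partial_yG$, which is positive on $D$ for small $\epsilon$. We have $\partial_jG=0$ on $y=-f$ and $\partial_jG=\epsilon\,\partial_ju$ on $y=0$. Since $\alpha$ is increasing in $y$, it maps $D$ bijectively onto $D'$.

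We claim that $\beta$ maps $D$ bijectively onto itself. The map $b=\ell^{-1}\circ\beta\circ\ell$ is given by
\[
b(x,s)=\Bigl(x',\ 1+(s-1)\frac{f(x)}{f(x')}\Bigr),\qquad x'=x+\frac{2\epsilon s\,u(x)}{f(x)}\,\mathbf e_j .
\]
For small $\epsilon$, the coordinate $x'_j$ increases from $0$ to $1$ with $x_j$, so $b$ is defined on $I^{n+1}$. It maps each facet into the hyperplane that contains it, and it tends to the identity in the $C^1$ norm as $\epsilon\to0$. So, for small $\epsilon$, it is an injective local diffeomorphism, and each of its coordinates increases strictly from $0$ to $1$ with the corresponding variable. Thus it maps the interior of the cube into the interior and the boundary into the boundary. The image of the interior is then open and closed in the interior, and $b$ is onto. This proves the claim.

The map $\alpha\circ\beta^{-1}:D\fun D'$ is a bijection with Jacobian $1$. It is Nash near the compact set $D$, and hence extends to a Nash diffeomorphism of neighborhoods. Now take $\varphi=\ell'^{-1}\circ\alpha\circ\beta^{-1}\circ\ell$.
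\end{proof}

\begin{thm}\label{moser}
Let $f,g\in\Nash_n$ be positive. They have the same formal period if and only if, for some $m\geq n$, there is a Nash diffeomorphism $\varphi$ of $I^m$, defined over $R$, such that
\[
f=(g\circ\varphi)\cdot\jcb\varphi .
\]
\end{thm}

\begin{proof}
The ``if'' direction is Lemma~\ref{summable}(2). Suppose that the formal periods agree. By Theorems~\ref{main} and~\ref{nash}, $g-f\in\St$. The element \eqref{St} formed with a function $h$ equals $\partial_ju$, where
\[
u=h-(1-x_j)\,h|_{x_j=0}-x_j\,h|_{x_j=1}
\]
vanishes on the faces $x_j=0$ and $x_j=1$. So, after increasing $n$, we may write $g-f=\sum_{k=1}^r\partial_{j_k}u_k$ with functions $u_k\in\Nash_n$ of this kind. For a positive integer $M$ consider
\[
f_{a,b}=f+\frac aM(g-f)+\frac1M\sum_{k=1}^b\partial_{j_k}u_k,\qquad0\leq a<M,\quad0\leq b\leq r.
\]
These functions are within $O(1/M)$ of the segment between $f$ and $g$. Hence, for all large $M$, they lie in one set $\mathcal F$ as in Lemma~\ref{step}. For $M$ large enough, that lemma gives $f_{a,b-1}\approx f_{a,b}$ for all $a$ and all $b\geq1$. Since $f_{0,0}=f$, $f_{a,r}=f_{a+1,0}$, and $f_{M-1,r}=g$, we conclude that $f\approx g$.
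\end{proof}

\section{The period conjecture}

In this section $R=\Ralg$ and $C=\overline\Q$.

\begin{thm}\label{conj}
The statements \textup{(P1)--(P5)} of the introduction are equivalent.
\end{thm}

\begin{proof}
We show that each of them is equivalent to the injectivity of $\vol:\V\fun\R$. Separating real and imaginary parts, we see that this is the same as the injectivity of $\vol:\V_C\fun\CC$. Since $\vol\circ\,\Psi=\ev$, the claim for (P1) follows from Theorem~\ref{main}, and then the claim for (P3) from Corollary~\ref{ayoub}. For (P2) it is Proposition~\ref{KZ}. For (P4), every element of $\V$ has the form $[X]-[Y]$ with $X$ and $Y$ bounded in the same $R^n$. By Lemma~\ref{cancel}, it is zero exactly when $X$ and $Y$ are stably equidecomposable.

If $\vol$ is injective then (P5) is the case $g=1$ of Theorem~\ref{moser}. Conversely, assume (P5) and let $v\in\V$ have volume $0$. By Theorem~\ref{nash}, $v=\int h$ for some $h\in\Nash$. For a small rational $\epsilon>0$, the function $1+\epsilon h$ is positive and has Lebesgue integral $1$. So it is the Jacobian of a Nash diffeomorphism of a cube, and Lemma~\ref{summable}(2) gives $1+\epsilon v=1$. Thus $v=0$.
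\end{proof}

Write $2\pi i$ for the symbol $(\mathbb G_m,\emptyset,dz/z,[\partial\Delta])$, where $\Delta\subseteq R^2=C$ is the closed unit disc. By the theorem of Nori and Kontsevich \cite[\S13.1]{HMS}, $\Per[(2\pi i)^{-1}]$ is the coordinate ring of the torsor of isomorphisms between the de~Rham and the Betti realizations of Nori motives. The strong form of Grothendieck's period conjecture says that the comparison isomorphism is dense in this torsor, that is, that $\ev$ is injective on $\Per[(2\pi i)^{-1}]$.

\begin{cor}\label{groth}
We have $\Per[(2\pi i)^{-1}]\cong\V_C[[\Delta]^{-1}]$. In particular, every relation between motivic periods follows from the three rules after multiplication by a power of $\pi$. The strong form of Grothendieck's period conjecture holds if and only if, for all bounded definable $X,Y\subseteq R^n$ of equal volume, there is a $k$ such that
\[
X\times\Delta^k\sim Y\times\Delta^k .
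\]
\end{cor}

\begin{proof}
On the unit circle $dz/z=\bar z\,dz$. By Propositions~\ref{Psi} and~\ref{stokes},
\[
\Psi(2\pi i)=\int_\Delta d\bar z\wedge dz=2i[\Delta].
\]
With Theorem~\ref{main} and Proposition~\ref{KZ}, this gives the first two assertions. It also shows that the conjecture holds if and only if each element of the kernel of $\vol$ is annihilated by a power of $[\Delta]$. By Lemma~\ref{cancel}, $[\Delta]^k([X]-[Y])=0$ means that
\[
X\times\Delta^k\times I^l\sim Y\times\Delta^k\times I^l
\]
for some $l$. For $t\in(-1,1)^l$, conjugate such an equidecomposition by the affine map that carries the $j$th factor $I$ onto the chord of $\Delta$ over $t_j$, for each $j$. Letting $t$ vary, we obtain an equidecomposition of $X\times\Delta^{k+l}$ with $Y\times\Delta^{k+l}$.
\end{proof}

\begin{rem}
Every known case of (P1) now yields algebraic diffeomorphisms. For instance, Huber and W\"ustholz \cite[Chapter~13]{HW} show that all linear relations between the values of symbols with $\dim X\leq1$ come from the relations in Definition~\ref{def:P}. By the proof of Theorem~\ref{nash}, the formal period of a function in $\Nash_1$ is such a symbol. So (P5) holds unconditionally for $n=1$, although the primitive of $f$, which solves the problem without extra variables, is in general transcendental.
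\end{rem}

\end{document}
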